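# Torsion homology growth at the rate vol/6π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic 3-manifold has a tower of finite covers $M_i$, with injectivity radius tending to infinity, such that $\log|\mathrm{Tor}\,H_1(M_i;\mathbb Z)|/\mathrm{vol}(M_i)\to1/6\pi$. More generally, we prove Lê's torsion growth conjecture, in its form allowing non-regular covers, for all irreducible 3-manifolds with empty or toroidal boundary. We also exhibit a hyperbolic 3-manifold with exponential torsion growth in a cofinal tower of regular covers.

## 1. Introduction

Lackenby [La] studied how fast the rank and order of first homology can grow in finite covers. For hyperbolic 3-manifold groups he found normal subgroups of index $n$ whose mod 2 homology has rank at least $n/(\sqrt{\log n}\log\log n)$. By the work of Agol and Wise these groups are large, so linear growth of rank does occur. For covers that approximate the universal cover, the central question is the order of the torsion.

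All manifolds below are orientable. Let $X$ be a compact, connected, irreducible 3-manifold with empty or toroidal boundary. Put $G=\pi_1X$, and let $\mathrm{vol}(X)$ be the total volume of its hyperbolic pieces. Write $t(H)=|\mathrm{Tor}\,H_1(H;\mathbb Z)|$. For finite index subgroups, write $G_i\to1$ if each $g\ne1$ fixes a vanishing proportion of $G/G_i$. For hyperbolic $X$ this is Benjamini–Schramm convergence to $\mathbb H^3$. Lê [Le2, Theorem 2] proved that $G_i\to1$ implies
$$\limsup_i\frac{\log t(G_i)}{[G:G_i]}\le\frac{\mathrm{vol}(X)}{6\pi}.\tag{1.1}$$
He conjectured that this bound is attained by some sequence [Le2, Conjecture 1(b)], and even by normal subgroups [Le2, Conjecture 1(a)]. Bergeron–Venkatesh [BV] and Lück [Lu2] conjectured equality for congruence towers and for all cofinal regular towers, respectively.

**Previous results.**

- Bergeron and Venkatesh [BV] proved the analogue with strongly acyclic coefficients. These exclude $\mathbb Z$.
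- Liu [Li1] found, for closed hyperbolic $X$, non-normal chains with trivial intersection and exponential torsion growth. Trivial intersection is much weaker than $G_i\to1$, and Guo [Gu] found such chains for a cusped manifold with no torsion at all.
- Liu [Li2] proved that every pseudo-Anosov map has a homological eigenvalue off the unit circle in some finite cover.
- The general determinant approximation conjecture, a proposed route to equality in (1.1), is false (Kammeyer [Ka]).

To my knowledge, no hyperbolic 3-manifold was known to have a sequence $G_i\to1$ with positive growth rate (see [Le2]). No finitely presented group was known to have exponential growth of $t(G_i)$ along a normal chain with trivial intersection (see [ABFG], [AF]).

**Theorem A.** *For every $X$ as above there are finite index subgroups $G\ge K_1\ge G_1\ge K_2\ge G_2\ge\cdots$, with $K_i\lhd G$ and $\bigcap K_i=1$, such that*
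$$\lim_i\frac{\log t(G_i)}{[G:G_i]}=\frac{\mathrm{vol}(X)}{6\pi}.$$

This proves Lê's Conjecture 1(b). It follows from a quantitative strengthening of [Li2]. Let $f$ be an orientation-preserving homeomorphism of a compact connected surface $S$ with $\chi(S)<0$, and let $M_f$ be its mapping torus. Given a finite cover $\tilde S\to S$ of degree $d$, lift a power $f^k$ and put
$$h(\tilde S)=\frac1{kd}\sum_\lambda\log^+|\lambda|,$$
summed over the eigenvalues of the lift on $H_1(\tilde S;\mathbb C)$. Any two lifts have a common power, so this is independent of choices. For a disconnected cover it is a weighted average over the components.

**Theorem B.** $\ \sup_{\tilde S}h(\tilde S)\ge\mathrm{vol}(M_f)/6\pi$.

**Theorem C.** *There is an explicit finite-volume hyperbolic 3-manifold whose fundamental group $G$ has a chain of finite index normal subgroups $G_i$, with trivial intersection, such that $\liminf_i\log t(G_i)/[G:G_i]\ge\log(4/3)$.*

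We do not obtain the exact rate for regular covers, and we prove nothing about congruence covers.

**Method.** The difficulty is to control small eigenvalues of Laplacians. We cut the manifold along a surface and study the infinite cover made of a tree of compact pieces. There a nearly harmonic cochain has almost no flux through any cutting surface. A property of the pieces (§3) shows that such cochains are rare, uniformly in suitable coefficients (§§2, 4). We then replace the tree by a specially wired finite graph (§§5, 6). The proof of Theorem C (§7) is independent.

### Standard facts

We use freely the theorems of Thurston, Gabai, Kahn–Markovic, Haglund–Wise, Wise, Agol and Przytycki–Wise, as presented in [AFW]. Let $\mathbb T$ be the unit circle, and let $m(P)=\int_{\mathbb T^r}\log|P|$ be the Mahler measure of a polynomial. Jensen's formula, applied one variable at a time, gives
$$\log|P(z)|\le m(P)+\sum_i\deg_{z_i}(P)\log(1+|z_i|)\qquad(z\in\mathbb C^r).\tag{1.2}$$
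If an infinite cyclic cover of a finite complex $Y$ has Alexander polynomial $\Delta\neq0$, then the associated $q$-fold covers satisfy [Le1]
$$\limsup_q\tfrac1q\log|\mathrm{Tor}\,H_1(Y_q;\mathbb Z)|=m(\Delta).\tag{1.3}$$

For a closed triangulated 3-manifold $M$ and an acyclic unitary representation $U$ of $\pi_1M$, the logarithmic Reidemeister torsion is
$$\tau(U)=\tfrac12\log\det\Delta_1-\log\det\Delta_0-\tfrac12\log\det\Delta_3,$$
where $\Delta_p$ is the Laplacian on $C^p(M;U)$. Put $\tau(U)=-\infty$ if $U$ is not acyclic. With Fuglede–Kadison determinants, the same formula defines $\tau(U\otimes\ell^2Q)$ for a homomorphism $\pi_1M\to Q$. For hyperbolic $M$ we have [Lu1, Theorem 4.3]
$$\tau(\ell^2\pi_1M)=\mathrm{vol}(M)/6\pi.\tag{1.4}$$

## 2. Representations

Call a sequence $V_i$ of nonzero finite-dimensional unitary representations of $G$ *tempered* if
$$\limsup_i\|V_i(a)\|\le\|a\|_{C_r^*G}\qquad\text{for all }a\in\mathbb CG.$$
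Equivalently, it defines a unital $*$-homomorphism
$$C_r^*G\longrightarrow\textstyle\prod_i\mathrm{End}(V_i)\big/\bigoplus_i\mathrm{End}(V_i).\tag{2.1}$$
Call it *good* if, moreover, $V_i\subset\ell^2(Y_i)$ for finite $G$-sets $Y_i$ with $\dim V_i/|Y_i|\to1$.

Both properties survive restriction to subgroups and induction from finite index subgroups. A tempered sequence stays tempered if each $V_i$ is replaced by a direct sum of twists of $V_i$ by unitary characters. Indeed, the twists of a given $a$ form a compact subset of $\ell^1G$, and all have the same reduced norm.

**Lemma 2.1.** *A closed hyperbolic 3-manifold group has a good sequence. The normalised characters of any tempered sequence converge to the regular character.*

*Proof.* We follow the construction of Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP]. Free groups have good sequences, given by random permutations acting on the complement of the constants [BC]. Hence so does every finitely generated virtually free group $\Lambda$.

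If $U_j$ and $V_i$ are good for $\Lambda$ and $H$, then $U_j\otimes V_i$, with $j$ large in terms of $i$, is good for $\Lambda\times H$. Temperedness here follows from exactness of $C_r^*\Lambda$.

A right-angled Artin group has the form $A=H*_L(L\times\mathbb Z)$, where $H$ has fewer generators and $L$ is a retract of $H$, hence separable. In this situation [GKMP, Lemma 2.3] gives homomorphisms $\theta_i:A\to\Lambda_i\times H$, with $\Lambda_i$ finitely generated and virtually free, such that the reduced norm of $\theta_i(a)$ tends to that of $a$ for all $a\in\mathbb CA$. By induction and a diagonal argument, $A$ has a good sequence. Our group virtually embeds in some such $A$.

The last assertion holds because the reduced $C^*$-algebra of a torsion-free non-elementary hyperbolic group has a unique trace [Ha]. ∎

## 3. Pieces with geodesic boundary

Let $N$ be a smoothly triangulated compact hyperbolic 3-manifold with nonempty totally geodesic boundary, and put $\Gamma=\pi_1N$. In this section $K$ denotes a finite index normal subgroup of $\Gamma$, and $N_K$ the corresponding cover. "Deep" means contained in a suitable fixed subgroup of finite index.

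Let $V$ be a unitary representation of $K$. We norm cohomology using harmonic cochains. We have
$$H^1(\partial N_K;V)=\bigoplus_\alpha\mathcal H_\alpha,$$
summed over the boundary components. This space carries the Hermitian form $\omega(x,y)=i\langle x\cup\bar y,[\partial N_K]\rangle$. The form vanishes on the image $L$ of $H^1(N_K;V)$.

**Proposition 3.1.** *For each deep $K$ there are $\gamma,\theta>0$ such that the following hold for all sufficiently late terms $V$ of any tempered sequence for $K$.*

*(a) The Laplacians of $C^*(N_K;V)$, $C^*(\partial N_K;V)$ and $C^*(N_K,\partial N_K;V)$ are at least $\gamma$, except in degrees $1$, $1$ and $2$ respectively.*

*(b) Let $W_\alpha\subset\mathcal H_\alpha$ be subspaces on which $|\omega(x,y)|\le\gamma\|x\|\|y\|$. Let $W'$ be a subspace whose unit vectors all lie within $\gamma$ of both $L$ and $\bigoplus W_\alpha$. Then*
$$\dim W'\le\frac{1-\theta}2\sum_\alpha\dim W_\alpha.$$

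The strict improvement on $1/2$ is essential in §4.

### Proof of (a)

By (2.1), it suffices to prove invertibility of these Laplacians with coefficients $\ell^2\Gamma$. For $\partial N$ this follows from nonamenability and duality. The case of $(N,\partial N)$ is dual to that of $N$. For $N$, degree 0 follows from nonamenability, and $H^3=0$.

It remains to show that every $\ell^2$ 2-cocycle $c$ on the universal cover $\tilde N\subset\mathbb H^3$ has an $\ell^2$ primitive. We use a coning argument familiar from the work of Pansu and Bourdon.

Since $\Gamma$ is convex cocompact of infinite covolume, a ball of radius $t$ in $\tilde N$ meets $O(e^{\delta t})$ simplices, for some $\delta<2$ [Su]. Represent $c$ by its smooth Whitney form $\eta$. Put a limit point at $\infty$ in the upper half-space model. The upward unit speed flow $\Phi_t$, with generator $\xi$, maps $\tilde N$ into itself and contracts horizontal vectors by $e^{-t}$. Define a 1-cochain by
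$$b_t(e)=\int_e\Phi_t^*\iota_\xi\eta .$$
The map $\Phi_t$ is 1-Lipschitz and moves points a distance $t$. So each $\Phi_t(e)$ meets boundedly many simplices, and each simplex meets $O(e^{\delta t})$ of the $\Phi_t(e)$. Therefore $\|b_t\|\le Ce^{-t}e^{\delta t/2}\|c\|$. Since $\Phi_t^*\eta\to0$, Cartan's formula shows that $-\int_0^\infty b_t\,dt$ is the required primitive. ∎

### The reflection in $L$

We first study (b) with coefficients $\ell^2\Gamma$. Let $\Pi_j$ be the boundary planes of $\tilde N$, with stabilisers $C_j$. Let $\Omega_j\subset S^2$ be the round discs they cut off, and let $r_j$ be inversion in $\partial\Omega_j$. The discs have disjoint closures, and their union has full measure. The group $\Gamma$ acts freely on pairs $(j,k)$ with $j\ne k$.

Identify $\Pi_j$ with $\Omega_j$ by the Möbius map fixing their common boundary. The $L^2$ de Rham theorem [Do] gives
$$\mathcal H:=H^1(\partial N;\ell^2\Gamma)=\bigoplus_j\mathcal H_j,$$
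where $\mathcal H_j$ is the space of square-integrable harmonic 1-forms on $\Omega_j$. Give $\mathcal H$ the $L^2$ inner product, and let $P_j$ project onto $\mathcal H_j$. Then $\omega(x,y)=\langle Jx,y\rangle$, where $J=1$ on holomorphic forms and $J=-1$ on antiholomorphic forms.

By the proof of (a) and the exact sequence of the pair, the restriction $\rho:H^1(N;\ell^2\Gamma)\to\mathcal H$ is injective with closed image $L$. Let $R$ be the self-adjoint unitary equal to $1$ on $L$ and $-1$ on $L^\perp$. We claim that
$$Rx=\sum_{k\ne j}(r_j^*x)|_{\Omega_k}\qquad(x\in\mathcal H_j).\tag{3.1}$$

Call the right side $R'x$. Suppose $x=du$, with $u$ harmonic near $\overline{\Omega_j}$. Extend $u$ over $S^2\setminus\Omega_j$ by $u\circ r_j$, and then to a Euclidean Lipschitz function on the closed unit ball. Its coboundary on $\tilde N$ is square summable, because edges at distance $t$ from the origin have Euclidean length $O(e^{-t})$. On $\Pi_k$, the extension differs by $O(e^{-t})$ from the harmonic function with the same boundary values, and this difference is square summable over the vertices of $\Pi_k$. Hence $x+R'x\in L$.

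Since $\omega$ vanishes on $L$, that space is the graph of an isometry from a closed space of holomorphic forms to a closed space of antiholomorphic forms. The map $R'$ exchanges the two types, so the vectors just constructed show that the domain and range are everything. The isometry and its inverse are both given by $R'$, which proves (3.1).

Let $B$ be the orthogonal projection from all $L^2$ 1-forms on $\bigsqcup\Omega_j$ onto $\mathcal H$. For $k\ne j$, put $\Omega_{jk}=r_j\Omega_k$. These round discs are disjoint and relatively compact in $\Omega_j$, and they fill it up to measure zero. By (3.1),
$$P_jRP_j=0,\qquad Y_{jk}:=P_jRP_kRP_j=B\,1_{\Omega_{jk}}B.\tag{3.2}$$

The spectrum of the Laplacian on 1-forms of $\mathbb H^2$ is $\{0\}\cup[1/4,\infty)$. By the wave equation, $B$ is therefore a norm limit of invariant operators of finite hyperbolic propagation on the separate discs.

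It follows that, in the coordinates of harmonic cochains, *$J$ and $R$ are matrices over $C_r^*\Gamma$*. To see this, note that the harmonic cochain projections are such matrices, by the spectral gaps above. So is the Gram operator $\Theta=\mathcal W^*B\mathcal W$ of the $L^2$ inner product, where $\mathcal W$ is the Whitney map. The cup product is given by a group ring matrix, and $J$ is obtained by compressing it and multiplying by $\Theta^{-1}$. Finally,
$$R=2\rho(\rho^*\Theta\rho)^{-1}\rho^*\Theta-1.\tag{3.3}$$

### Recovering $J$ from $R$

For a $K$-orbit $\alpha$ of planes, that is, a component of $\partial N_K$, put $P_\alpha=\sum_{j\in\alpha}P_j$. Let $\mathfrak B$ be the $C^*$-algebra generated by $R$ and the $P_\alpha$ for all $K$. Put
$$E_K(T)=\sum_\alpha P_\alpha TP_\alpha,\qquad E(T)=\sum_jP_jTP_j.$$
Every $T\in\mathfrak B$ is a norm limit of operators of finite propagation on cochains. The $C_j$ are separable, so distinct planes in one $K$-orbit are far apart when $K$ is deep. Hence, as $K$ shrinks,
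$$E_K(T)\to E(T)\text{ in norm, and so }E(T)\in\mathfrak B.\tag{3.4}$$

**Lemma 3.2.** $J\in\mathfrak B$.

*Proof.* For a $\Gamma$-invariant set $U\subset\bigsqcup\Omega_j$, the mean value inequality gives $\|B1_UB\|\le C\,\mathrm{area}(U/\Gamma)$. Thus
$$1=\sum_{j\neq k}Y_{jk}\quad\text{converges in norm when grouped into }\Gamma\text{-orbits.}\tag{3.5}$$

*Step 1: the operator $Y^K_{jk}=\sum_{g\in K}Y_{gj,gk}$ lies in $\mathfrak B$.*

Let $O=K\cdot(j,k)$. For $K'\le K$, sum $P_\alpha RP_\beta RP_\alpha$ over the pairs $(\alpha,\beta)$ of $K'$-orbits for which $\alpha\times\beta$ meets $O$, and apply $E$. The result lies in $\mathfrak B$. It is the sum of the $Y_{j'k'}$ over a $K$-invariant set of pairs $O'\supset O$.

Any other $K$-orbit in $O'$ has a representative $(j,gk)$ with
$$g\in K'(C_j\cap K)C_k,\qquad g\notin(C_j\cap K)C_k.$$
Products of two quasiconvex subgroups of $\Gamma$ are separable [Mi]. So a deep $K'$ excludes any prescribed finite set of these other orbits. Step 1 now follows from (3.5).

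*Step 2: write $\mathrm{Per}(T)=\sum_{g\in\Gamma}gTg^{-1}$. Then $\mathrm{Per}(Y_{jk_1}\cdots Y_{jk_s})\in\mathfrak B$.*

Let $\chi_{g,k}$ be the indicator function of $Kg\Omega_{jk}$. By Step 1, $\mathfrak B$ contains
$$B\Big(\sum_{g\in K\backslash\Gamma}\chi_{g,k_1}B\chi_{g,k_2}B\cdots B\chi_{g,k_s}\Big)B.$$
The summands have mutually orthogonal ranges and mutually orthogonal supports. So the bracket is a multilinear contraction in its inner copies of $B$, uniformly in $K$. The same holds for the corresponding expression with $K=1$. If those copies of $B$ are replaced by an approximant of finite propagation, then the bracket for deep $K$ equals the bracket for $K=1$. Therefore the displayed operators converge in norm to $\mathrm{Per}(Y_{jk_1}\cdots Y_{jk_s})$.

*Step 3: a calculation in one disc.*

Fix $(j,k)$, and let $\mathfrak C$ be the $C^*$-algebra generated by the $Y_{jl}$ with $l\neq j$. Choose coordinates in which $\Omega_j$ is the unit disc and $\Omega_{jk}=\{|z|<r\}$. Then
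$$Y_{jk}=\sum_{n\ge1}r^{2n}q_n,$$
where $q_n\in\mathfrak C$ projects onto the span of $z^{n-1}dz$ and its conjugate. Likewise, if some $\Omega_{jl}$ has hyperbolic centre $a$, then $\mathfrak C$ contains the projection $q^a$ onto the span of $(1-\bar az)^{-2}dz$ and its conjugate.

The set of centres is $C_j$-invariant, so we can choose centres $a,b$ with $\bar ab\notin\mathbb R$. The operator $q_1q^aq^bq_1$ multiplies $dz$ by a positive multiple of the non-real number $(1-a\bar b)^{-2}$, and multiplies $d\bar z$ by the conjugate number. Hence $Jq_1\in\mathfrak C$. Now $q^a(Jq_1)q^a$ is a positive multiple of $Jq^a$, and $q_n(Jq^a)q_n$ is a positive multiple of $Jq_n$. So $Jq_n\in\mathfrak C$ for every $n$.

*Step 4: summation.*

Since $\mathrm{Per}(Y_{jk}^2)\le1$, we have $\|\mathrm{Per}(Y_{jk}TY_{jk})\|\le\|T\|$. By Step 2, these operators lie in $\mathfrak B$ for all $T\in\mathfrak C$. In particular $\mathrm{Per}(Jq_n)\in\mathfrak B$.

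Also $r^nq_n\le B1_{\{|z|<\sqrt r\}}B$, and the translates of this larger disc have bounded overlap. Thus $\|\mathrm{Per}(Jq_n)\|\le Cr^{-n}$, and
$$\mathrm{Per}(JY_{jk})=\sum_nr^{2n}\,\mathrm{Per}(Jq_n)\in\mathfrak B.$$
Sum over the $\Gamma$-orbits of pairs, using (3.5). ∎

### Proof of (b)

Choose a noncommutative polynomial $Z$ in $R$ and finitely many $P_\alpha$ with $\|Z-J\|<1/4$. By the Leibniz rule there is $\kappa\ge1$, depending only on this polynomial, such that
$$\|[Z,p]\|_2\le\kappa\|(1-p)Rp\|_2.\tag{3.6}$$
Here $\|\cdot\|_2$ is the Hilbert–Schmidt norm. The inequality holds for any self-adjoint unitary matrix $R$, any projections $P_\alpha$, and any projection $p$ commuting with the $P_\alpha$.

Put $c=(4\kappa)^{-2}$. By (3.2) and (3.4), every deep $K$ satisfies $\|E_K(R)\|<c/4$ and preserves the orbits occurring in $Z$. Fix such a $K$ and a tempered sequence $V_i$.

Using (2.1), lift $\Theta$ to uniformly bounded, uniformly positive operators on $H^1(\partial N_K;V_i)$ that preserve each $\mathcal H_\alpha$. They define inner products uniformly equivalent to the cochain ones. With respect to these, let $R$ be the reflection in $L$ and let $J$ represent $\omega$. These operators are given by (3.3) and the cup product formula, so they represent the images of the previous $R$ and $J$ under (2.1). For large $i$, therefore,
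$$\|Z-J\|\le\tfrac14,\qquad\|E_K(R)\|\le\tfrac c4,\qquad\|Jx\|\ge\tfrac34\|x\|.$$

Let $p$ project onto $\bigoplus W_\alpha$, and let $w$ be its rank. For small $\gamma$ we have $\|pJp\|\le1/4$, so $\|(1-p)Zp\|_2\ge\sqrt w/4$. By (3.6), $\|(1-p)Rp\|_2^2\ge cw$. The eigenvalues $\lambda_1,\dots,\lambda_w$ of $pRp$ on the range of $p$ thus satisfy
$$\sum\lambda_s^2\le(1-c)w,\qquad\sum\lambda_s=\mathrm{Tr}(pE_K(R))\le cw/4.$$
Hence $\sum(1+\lambda_s)^2\le(2-c/2)w$.

On the other hand, the min-max principle applied to $pW'$ gives at least $\dim W'$ eigenvalues that are at least $1-O(\gamma)$. For small $\gamma$ this proves (b) with $\theta=c/8$. ∎

## 4. Convergence on a tree of pieces

**Lemma 4.1.** *Every closed hyperbolic 3-manifold has a finite cover $M$ containing a closed, co-oriented, incompressible surface $\Sigma$ such that:*

*(i) each piece obtained by cutting along $\Sigma$ is a manifold $N_K$ satisfying Proposition 3.1;*

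*(ii) the class $\phi$ dual to $\Sigma$ has Thurston norm $|\chi(\Sigma)|$ and lies in the closure of a fibred cone.*

*Proof.* Take a closed quasi-Fuchsian surface subgroup $C$. It is separable and a virtual retract. Only finitely many double cosets $CgC$ have $C\cap gCg^{-1}\ne1$ [GMRS]. So in some finite cover $C$ is a malnormal retract, represented by an embedded surface.

The retraction shows that this surface is nonseparating and norm-minimising. Malnormality shows that its complement $N$ is acylindrical. By Thurston, $N$ has a hyperbolic metric with totally geodesic boundary.

By [Ag, Theorem 5.1], the dual class lies in the closure of a fibred cone in some finite cover. Finite index subgroups of $\pi_1N$ are separable in the ambient group, so every sufficiently deep regular cover also satisfies (i). Take $\Sigma$ to be the full preimage of the surface. It is norm-minimising because the Thurston norm is multiplicative under finite covers. ∎

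Fix such an $M$, and put $G=\pi_1M$. Let $F$ be the fundamental group of the graph dual to $\Sigma$. It is a free quotient of $G$.

**Proposition 4.2.** *For every tempered sequence $V_i$ of representations of $G$, the complex $C^*(M;V_i\otimes\ell^2F)$ is $L^2$-acyclic for large $i$, and*
$$\frac{\tau(V_i\otimes\ell^2F)}{\dim V_i}\longrightarrow\frac{\mathrm{vol}(M)}{6\pi}.$$

The flux argument below is inspired by Linnell's Fredholm module argument for free groups. Inequality (4.6) is a linear analogue of the entropy inequalities on trees of Bowen and Backhausz–Szegedy.

*Proof.* Let $V=V_i$ with $i$ large, and put $n=\dim V$. All constants are independent of $i$.

The $F$-cover $\hat M$ is a tree of compact pieces $N_v$ glued along surfaces $\Sigma_e$. Our complex consists of the $\ell^2$ cochains on $\hat M$ with coefficients in $V$. Proposition 3.1(a), applied on each piece, bounds $\Delta_0$ and $\Delta_3$ uniformly away from zero. Let $\mathcal E$ be the spectral subspace of $\Delta_1$ for $[0,\epsilon^2]$. We shall find $a>0$ such that
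$$\dim_F\mathcal E\le Cn\epsilon^a.\tag{4.1}$$
This suffices. It gives acyclicity, since $\chi(M)=0$. By Lemma 2.1, the normalised spectral measures converge weakly to those for $\ell^2G$. The bound (4.1) makes the logarithm uniformly integrable, and (1.4) identifies the limit.

*Step 1: restriction to the surfaces.*

Put $\mathcal H_e=H^1(\Sigma_e;V)$ and $\mathcal H_v=\bigoplus_{e\ni v}\mathcal H_e$. Let $L_v\subset\mathcal H_v$ be the image of $H^1(N_v;V)$. For a 1-cochain $\xi$, let $x_e$ be the harmonic part of $\xi|_{\Sigma_e}$. Write $x=(x_e)$ and $x_v=(x_e)_{e\ni v}$. Proposition 3.1(a) gives
$$\sum_v\mathrm{dist}(x_v,L_v)^2\le C\|d\xi\|^2,\qquad\|\xi\|\le C(\|d\xi\|+\|d^*\xi\|+\|x\|).$$
The first inequality holds because $\xi|_{N_v}$ is within $C\|d\xi|_{N_v}\|$ of a cocycle.

For the second, subtract from $\xi$ a coboundary and a cochain of norm $O(\|d\xi\|+\|x\|)$, so that it vanishes on every $\Sigma_e$. The gap for the relative complexes in degree 1 then puts $\xi$ within $O(\|d\xi\|+\|x\|)$ of a coboundary. The projection of $\xi$ onto the coboundaries has norm $O(\|d^*\xi\|)$.

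For small $\epsilon$, the map $\xi\mapsto x$ thus carries $\mathcal E$ isomorphically onto a closed invariant subspace $\mathcal K\subset\bigoplus_e\mathcal H_e$, and
$$\sum_v\mathrm{dist}(x_v,L_v)^2\le C\epsilon^2\|x\|^2\qquad(x\in\mathcal K).\tag{4.2}$$

*Step 2: flux.*

Let $\omega_e$ be the Hermitian form of $\Sigma_e$. The form $\sum_{e\ni v}\pm\omega_e$ vanishes on $L_v$, and each edge has opposite signs at its two ends. Evaluate these forms on $x,y\in\mathcal K$ and sum over all vertices on one side of an edge $e$. The sum converges absolutely, and all edges except $e$ cancel. By (4.2) and Cauchy–Schwarz,
$$|\omega_e(x_e,y_e)|\le C\epsilon\|x\|\|y\|.\tag{4.3}$$

*Step 3: counting eigenvalues.*

Let $Q$ be $\epsilon^{-1}$ times the projection onto $\mathcal K$. Let $Q_e$ and $Q_v$ be its compressions to $\mathcal H_e$ and $\mathcal H_v$, and let $W_e(t)$ and $W_v(t)$ be their spectral subspaces for $(t,\infty)$. The singular value decompositions of the coordinate maps on $\mathcal K$ give two facts:

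- each unit vector in $W_e(t)$ or $W_v(t)$ is the restriction of some $x\in\mathcal K$ with $\|x\|^2\le1/(\epsilon t)$;
- every $x\in\mathcal K$ satisfies $\mathrm{dist}(x_e,W_e(t))^2\le\epsilon t\|x\|^2$.

By (4.3), $\omega_e$ has norm at most $C/t$ on $W_e(t)$. For $\Lambda>1$, a unit vector of $W_v(\Lambda t)$ has squared distance at most $C/\Lambda$ from $\bigoplus_{e\ni v}W_e(t)$. By (4.2), its squared distance from $L_v$ is at most $C\epsilon/(\Lambda t)$.

Fix large constants $\Lambda$ and $t_0$. Let $w_0(t)$ and $w_1(t)$ be the sums of $\dim W_v(t)$ and $\dim W_e(t)$ over the $F$-orbits of vertices and edges respectively. Each edge has two ends, so Proposition 3.1(b) gives
$$w_0(\Lambda t)\le(1-\theta)w_1(t)\qquad(t\ge t_0).\tag{4.4}$$
Again summing over orbits, define
$$\Psi_0(T)=\sum_v\mathrm{Tr}\frac{Q_v}{T+Q_v},\qquad\Psi_1(T)=\sum_e\mathrm{Tr}\frac{Q_e}{T+Q_e}.$$
Then $\Psi_s(T)=\int_0^\infty w_s(t)\,T(T+t)^{-2}\,dt$ for $s=0,1$. So (4.4) yields
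$$\Psi_0(\Lambda T)\le(1-\theta)\Psi_1(T)+Cn/T.\tag{4.5}$$

*Step 4: an inequality in the other direction.*

We claim that
$$\Psi_1(T)\le\Psi_0(T).\tag{4.6}$$
Extend the local inverses by zero. For $e\ni v$ we have $(T+Q_e)^{-1}\le(T+Q_v)^{-1}$. This follows from the formula
$$\langle A^{-1}x,x\rangle=\sup_y\big(2\,\mathrm{Re}\langle x,y\rangle-\langle Ay,y\rangle\big)\qquad(A>0).$$
Choose a root in the tree and match each edge with its farther endpoint. This matching is injective. Hence the bounded invariant operator
$$D=\sum_{\text{all }v}(T+Q_v)^{-1}-\sum_{\text{all }e}(T+Q_e)^{-1}$$
is positive. So $\Psi_0(T)-\Psi_1(T)=\mathrm{Tr}_F(DQ)\ge0$, proving (4.6).

Combining (4.5) and (4.6) gives $\Psi_1(\Lambda T)\le(1-\theta)\Psi_1(T)+Cn/T$. As $\Psi_1$ is decreasing and at most $Cn$, iteration gives $\Psi_1(T)\le CnT^{-a}$ for $T\ge1$ and some $a>0$. Finally, $Q_e\le1/\epsilon$, so
$$\dim_F\mathcal K=\sum_e\mathrm{Tr}(\epsilon Q_e)\le2\Psi_1(1/\epsilon)\le Cn\epsilon^a.\qquad∎$$

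## 5. From the tree to a finite graph

Let $\mathbb F$ be free on $x_1,\dots,x_d$. Let $Z$ be a finite $\mathbb F$-set, and mark some edges of its Schreier graph. Give each marked edge a weight $z_e$, and give all other edges weight 1. For weights in $\mathbb T$, the weighted permutation matrices define a unitary representation $\sigma_z$ on $\ell^2Z$.

**Proposition 5.1.** *For any complex square matrices $A_1,\dots,A_d$ of the same size and any $\epsilon>0$, there is a marked $Z$ such that*
$$\frac1{|Z|}\int\log\Big|\det\Big(1-\sum_jA_j\otimes\sigma_z(x_j)\Big)\Big|\,dz\ \ge\ \log{\det}_{\mathbb F}\Big(1-\sum_jA_j\otimes x_j\Big)-\epsilon.$$

*Proof.* Put the $A_j$ in simultaneous block triangular form with irreducible diagonal blocks. Both determinants factor over the blocks, and zero blocks contribute nothing. We construct one $Z$ that works for all the other blocks.

For a positive word $u=j_1\cdots j_h$, write $A_u=A_{j_h}\cdots A_{j_1}$. Consider one block, and let $\nu_h(\xi)$ be the number of words of length $h$ with $A_u\xi\neq0$. It is nondecreasing in $h$, since the $A_j$ have no common kernel. The vectors for which it is bounded form an invariant subspace. Call the block *thin* if this subspace is everything, and *thick* if it is zero. A block is thin exactly when the number of nonzero $A_u$ of length $h$ is bounded. So the transposed block has the same type.

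*Thin blocks.* For an infinite word $\beta$, let $E_\beta$ be the space of vectors killed by every word that is not an initial segment of $\beta$. Some $E_\beta$ is nonzero, because $\nu_h(\xi)$ is eventually constant. The first letter of $\beta$ maps $E_\beta$ injectively into the space of the shifted word, and the other letters kill it. The $E_\beta$ are linearly independent, so some nonzero $E_\beta$ has $\beta$ periodic.

An eigenvector of its return map generates the whole block, which is therefore a weighted cycle. Its determinant in any representation is that of $1-\lambda w$, for a scalar $\lambda$ and a nonempty positive word $w$. Both normalised logarithmic determinants in the proposition then equal $\log^+|\lambda|$, provided every directed cycle of $Z$ contains a marked edge.

*Thick blocks.* By compactness of projective space, $\min_{\xi\ne0}\nu_h(\xi)\to\infty$, and likewise for the transposes. So, for large $h$, we may discard any prescribed number of words of length $h$, and the remaining $A_u$ still have no common kernel and have images spanning the block.

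By Burnside's theorem, the $A_p$ with $p$ nonempty span the full matrix algebra of the block. Hence so do the products $A_vA_pA_u$ with $u,v$ among the remaining words. Choosing a basis greedily, we can write each matrix unit of each thick block as
$$E_{ba}=\sum_s\lambda_sA_{v_s}A_{p_s}A_{u_s},\qquad|u_s|=|v_s|=h.\tag{5.1}$$
We arrange that, across all these expressions, no $u_s$ is repeated and no $v_s$ is repeated. Fix these data. The implied constants below depend only on them and on the $A_j$.

*A large minor.* Let $T=\sum A_j\otimes x_j$ for a thick block, and let $\ell$ be large. For $\zeta\in\mathbb T$, the substitution $x_j\mapsto\zeta x_j$ preserves the trace. Therefore
$$\ell\log{\det}_{\mathbb F}(1-T)=\log{\det}_{\mathbb F}(1-T^\ell)\le\tfrac12\log{\det}_{\mathbb F}\big(1+(T^\ell)^*T^\ell\big)+O(1).$$
The last operator is at least 1, so its determinant is approximated in sufficiently large finite quotients of $\mathbb F$ along a residual chain. Fix one such quotient $Y$ for all the blocks, and write $T_Y$ for the resulting matrix.

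By Cauchy–Binet, $\det(1+(T_Y^\ell)^*T_Y^\ell)$ is the sum of the squared moduli of all minors of $T_Y^\ell$. There are $e^{O(|Y|)}$ minors. So there are sets $I$ of rows and $I'$ of columns with
$$\log|\det(T_Y^\ell)_{I,I'}|\ge|Y|\big(\ell\log{\det}_{\mathbb F}(1-T)-O(1)\big).\tag{5.2}$$
Choose a bijection $I\to I'$.

*Wiring.* Start with the vertices $Y\times\{0,\dots,\ell\}$ and the edges $(y,t)\to(x_jy,t+1)$ labelled $j$. These will be the only unmarked edges. They contain no directed cycle, which takes care of the thin blocks.

Attach to each $(y,\ell)$ a full outgoing labelled tree of depth $h$. Attach to each $(y,0)$ a full incoming labelled tree of depth $h$. Suppose the bijection for some block sends coordinate $a$ at $y$ to coordinate $b$ at $y'$. For each term of (5.1), add a new path labelled $p_s$ from the leaf $u_s$ of the outgoing tree at $y$ to the leaf $v_s$ of the incoming tree at $y'$.

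No leaf is used twice, so each label defines a partial permutation. Add edges to complete these to permutations of the same vertex set. The resulting $Z$ has $(\ell+O(1))|Y|$ vertices and $O(|Y|)$ marked edges.

Now fix a thick block and evaluate its determinant polynomial at the following weights. Tree edges have weight 1. Each new path belonging to this block has weight $\zeta\lambda_s$ on its first edge and weight 1 on its other edges. All remaining marked edges have weight 0.

By (5.1), the value is $\det(1-\zeta PT_Y^\ell)$, where $P$ is the partial permutation matrix of $I\to I'$. Its coefficient of $\zeta^{|I|}$ is, up to sign, the minor in (5.2). So for some $\zeta\in\mathbb T$ its modulus is at least that of the minor.

The determinant polynomial has $O(|Y|)$ variables and bounded degree in each, and our weights are bounded. By (1.2), its Mahler measure is at least $|Y|(\ell\log\det_{\mathbb F}(1-T)-O(1))$. Divide by $|Z|$ and take $\ell$ large. ∎

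## 6. Proofs of Theorems A and B

### Theorem B for a pseudo-Anosov map of a closed surface

By the normalisation of $h$, we may replace $M_f$ by a finite cover $M$ as in Lemma 4.1. We still write $S$ for its fibre, and we let $\psi:G\to\mathbb Z$ be the class of the fibration. Put $v_0=\mathrm{vol}(M)/6\pi$.

*Step 1: a determinant formula.*

Let $\mathbb F$ be free on generators $x_e$ indexed by the components of $\Sigma$. Recording signed crossings defines a homomorphism $G\to\mathbb F$ with image $F$.

Let $V$ be a late term of a tempered sequence, and put $n=\dim V$. The pieces and the surfaces have cohomology only in degree 1. Restriction to $\Sigma$ from its two sides gives two square matrices of size $n|\chi(\Sigma)|$,
$$D_0,D_1:\bigoplus_vH^1(N_v;V)\longrightarrow\bigoplus_eH^1(\Sigma_e;V).$$
Let $P_e$ be the projection onto the summand of $e$. With the sides suitably named, the Mayer–Vietoris formula for torsion gives
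$$\tau(V\otimes\sigma)=c(V)\dim\sigma+\log\Big|\det\Big(D_0\otimes1-\sum_eP_eD_1\otimes\sigma(x_e)\Big)\Big|\tag{6.1}$$
for every finite-dimensional unitary representation $\sigma$ of $\mathbb F$. The constant $c(V)$ comes from the torsions of the pieces and surfaces, on which $\sigma$ is trivial. The same formula, with the same $c(V)$, holds for $\sigma=\ell^2\mathbb F$ with $\dim\sigma=1$ [Lu1, Theorem 3.35]. Its left side is then $\tau(V\otimes\ell^2F)$.

*Step 2: there is a good sequence for which $D_0$ is invertible.*

Let $\psi_1$ be an integral class in an open fibred cone whose closure contains $\phi$. Over the field $\mathbb C(s,t)$, Mayer–Vietoris shows that the Reidemeister torsion $\Delta(s,t)$ of $V\otimes s^{\psi_1}t^\phi$ is $\det(D_0(s)-tD_1(s))$, up to a monomial and a factor in $\mathbb C(s)^\times$.

The *breadth* of a Laurent polynomial is its top exponent minus its bottom exponent; extend this to quotients by subtraction. For every $l\geq0$ the class $\psi_1+l\phi$ is fibred. So, for large $l$, the function $\Delta(u,u^l)$ is nonzero, and its breadth is $n$ times the Thurston norm of $\psi_1+l\phi$. Divide by $l$ and let $l\to\infty$. By Lemma 4.1(ii), the breadth of $\Delta$ in $t$ is $n|\chi(\Sigma)|$, which is the size of the matrices. Hence $\det D_0(s)\neq0$.

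Invertibility of $D_0$ says that the pieces are acyclic relative to one side of $\Sigma$. This is a Zariski open condition on the twisting parameter. So it holds for $V\otimes s^{\psi_1}$ for all but finitely many $s\in\mathbb T$.

Start with a good sequence $V_i$. Replace $V_i$ by the sum of its twists $V_i\otimes\zeta^{\psi_1}$ over all $q_i$-th roots of unity, omitting the finitely many exceptions. If the $q_i$ are large enough, the new sequence is good and has $D_0$ invertible.

*Step 3: the monodromy.*

For a unitary representation $U$ of $G$, put $\mu(U)=\sum\log^+|\lambda|$, summed over the eigenvalues of the monodromy on $H^1(S;U)$. This is nonnegative and additive under direct sums. For a finite $G$-set $Y$, the number $\mu(\ell^2Y)/|Y|$ is the value of $h$ on the corresponding cover of $S$. If $H^0(S;U)=0$, the torsion formula for a mapping torus is
$$\tau(U\otimes s^\psi)=\sum_\lambda\log|1-s\lambda|\qquad(s\in\mathbb T).\tag{6.2}$$
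For large $i$ this applies to $U=V_i\otimes\sigma$, for every $\sigma$. Indeed, $\pi_1S\cap\pi_1\Sigma_e$ is nonamenable and maps trivially to $\mathbb F$, and it has no invariant vector in $V_i$.

Fix $\epsilon>0$ and an integer $q>|\chi(S)|/\epsilon$. Put
$$U_i=\bigoplus_{\zeta^q=s_i}V_i\otimes\zeta^\psi,$$
with $s_i\in\mathbb T$ generic, so that $D_0$ is invertible for $U_i$. The sequence $U_i$ is tempered. Fix $i$ large, and put $n=\dim V_i$.

Apply Proposition 5.1 to the matrices $A_e=D_0^{-1}P_eD_1$ of $U_i$. By (6.1) and Proposition 4.2, we obtain a marked set $Z$ with
$$\int\tau(U_i\otimes\sigma_z)\,dz\ge qn|Z|(v_0-\epsilon).$$
On the other hand, (6.2) gives
$$\tau(U_i\otimes\sigma_z)=\sum_\lambda\log|1-s_i\lambda^q|\le q\,\mu(V_i\otimes\sigma_z)+n|Z||\chi(S)|\log2.$$
Therefore $\int\mu(V_i\otimes\sigma_z)\,dz\ge n|Z|(v_0-2\epsilon)$.

The integrand is continuous, since $H^1(S;V_i\otimes\sigma_z)$ has constant dimension. Approximate the integral by the average over those $z$ whose coordinates are $l$-th roots of unity. The direct sum of these $\sigma_z$ is the permutation representation of a finite abelian cover $Z'$ of $Z$. For large $l$, using $V_i\subset\ell^2Y_i$, we get
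$$\mu(\ell^2(Y_i\times Z'))\ge\mu(V_i\otimes\ell^2Z')\ge n|Z'|(v_0-3\epsilon).$$
As $n/|Y_i|\to1$, this proves Theorem B in this case.

### Theorem B in general

Suppose first that $f$ is pseudo-Anosov and $\partial S\ne\emptyset$. For every large $b$, there is a finite cover $S_1\to S$ in which every boundary circle has degree exactly $b$. To obtain it, fill $\partial S$ with cone points of order $b$ and take a surface covering the resulting orbifold.

Lift a power of $f$ to $S_1$. In the mapping torus, the boundary slopes of the fibre have length at least $cb$ on the lifted cusp cross-sections, where $c>0$ depends only on $f$. By [FKP, Theorem 1.1], filling these slopes gives a closed hyperbolic manifold whose volume is at least $(1-(2\pi/cb)^2)^{3/2}$ times the unfilled volume. Its fibre is $S_1$ capped with discs.

Apply the closed case, and then remove the preimages of the discs. This changes the homological spectrum only by roots of unity. Thus, for every $\epsilon>0$ and every sufficiently large $b$, there is a cover of $S$ with $h\ge\mathrm{vol}(M_f)/6\pi-\epsilon$ and all boundary degrees equal to $b$.

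For general $f$, pass to a power whose Nielsen–Thurston pieces are invariant and are each pseudo-Anosov or the identity. Then $\mathrm{vol}(M_f)$ is the sum of the volumes of the mapping tori of the pseudo-Anosov pieces. Take the covers just constructed on those pieces, and arbitrary covers with the same boundary degree $b$ on the others. Take disjoint copies to make the total degrees equal, and glue them into a cover of $S$. By Mayer–Vietoris, the eigenvalues off the unit circle are those of the pieces. This proves Theorem B. ∎

### Proof of Theorem A

If $\mathrm{vol}(X)=0$, use residual finiteness and (1.1). Otherwise $X$ is virtually fibred.

Given $G_{i-1}$, choose a finite index normal subgroup $K_i\le G_{i-1}$ of $G$ that omits the first $i$ nontrivial elements in a fixed enumeration. Pass to a further cover that fibres, apply Theorem B, and then apply (1.3). This gives $G_i\le K_i$ with
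$$\frac{\log t(G_i)}{[G:G_i]}\ge\frac{\mathrm{vol}(X)}{6\pi}-\frac1i.$$
Each $g\ne1$ eventually has no fixed point on $G/G_i$. So (1.1) supplies the matching upper bound. ∎

## 7. Regular towers: proof of Theorem C

In this section $F$ is free on $x,y$, and $a=\frac12\log\frac43$.

**Lemma 7.1.** *Let $F_1\lhd F$ have finite index $n$. As the length of the shortest nontrivial element of $F_1$ tends to infinity,*
$$\frac1n\int_{\mathrm{Hom}(F_1,\mathbb T)}\log\big|\det(\mathrm{Ind}_{F_1}^F\chi)(1+x+y)\big|\,d\chi\ge a-o(1).$$

*Proof.* Put independent uniform weights in $\mathbb T$ on the $2n$ edges of the Cayley graph of $F/F_1$. The resulting representation is induced from a uniformly random character. So the integral is $m(P)$, where the determinant $P$ has degree at most one in each weight. We use three estimates.

First, $\mathbb E|P|^2$ counts the perfect matchings of a cubic bipartite graph on $2n$ vertices. By Voorhoeve [Vo], it is at least $(4/3)^n=e^{2an}$.

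Second, $\log\det_F(1+x+y)=a$ [BA]. The spectral moments converge uniformly in the weights, and $\log$ is a decreasing limit of continuous functions on $[0,3]$. Hence $\sup|P|\le e^{n(a+o(1))}$.

Third, reveal the weights one at a time. By Jensen's formula, each martingale difference of $\log|P|$ is an average of functions $\log|1+cz^{\pm1}|$ with $|c|\le1$. So it is at most $\log2$, and has conditional mean zero and conditional variance at most $\pi^2/12<1$. Since $e^u\le1+u+u^2$ for $u\le1$, it follows that
$$\mathbb E|P|^\lambda\le e^{\lambda m(P)+2n\lambda^2}\qquad(0<\lambda\le1).$$

Substitute these estimates into $\mathbb E|P|^2\le\sup|P|^{2-\lambda}\,\mathbb E|P|^\lambda$. We get $m(P)/n\ge a-2\lambda-o(1)$. Let $\lambda\to0$. ∎

**The manifold.** The pretzel link $P(2,2,2)$ is hyperbolic; its complement is the magic manifold. It bounds a pair of pants $\Sigma$, made of two discs and three bands with one full twist each. Cutting along $\Sigma$ gives a handlebody $N$, the exterior of a planar theta graph.

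This handlebody retracts onto the dual theta graph, whose edges $f_1,f_2,f_3$ pass through the three planar regions. The two push-offs of the $i$-th band are the loops $m_i=f_if_{i+1}^{-1}$ and $f_{i+1}^{-1}f_i$.

Put $x=m_1$ and $y=m_3^{-1}$. Since $m_1m_2m_3=1$, we have $\pi_1N=F$ and
$$\pi_1\Sigma_+=\langle m_1m_3^{-1},\,m_2m_3^{-1}\rangle=\langle xy,\ x^{-1}y^2\rangle.$$
The Fox Jacobian of these two generators is row equivalent to $\left(\begin{smallmatrix}1&x\\0&1+x+y\end{smallmatrix}\right)$. The same description holds for $\Sigma_-$, in another basis $x',y'$ of $F$.

In particular $\Sigma$ is incompressible, so it is isotopic to a totally geodesic surface [Ad]. The double of $N$ along $\Sigma_+\sqcup\Sigma_-$ is therefore a finite-volume hyperbolic manifold. This is our example. Its group is
$$G=\langle F,\bar F,t\mid u_i=\bar u_i,\ \ tv_it^{-1}=\bar v_i\ \ (i=1,2)\rangle,$$
where $u_i$ and $v_i$ are the above generators of $\pi_1\Sigma_+$ and $\pi_1\Sigma_-$. Let $r:G\to F$ be the folding retraction, with $r(t)=1$. Let $\phi$ be the exponent sum of $t$.

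The Fox matrix with columns $x,y,\bar x',\bar y'$ has the form $D=D_0+tD_1$, where $D_0$ and $D_1$ do not involve $t$. Up to trivial units, $D_0$ is row equivalent to a triangular matrix with diagonal entries
$$1,\quad1+x+y,\quad1,\quad1+\bar x'+\bar y'.$$

Choose $\beta:F\to\mathbb Z$ injective on $\{1,x,y\}$ and on $\{1,x',y'\}$. Put $\psi=\beta r+l\phi$. For any finite-dimensional unitary representation $U$, the matrix $(U\otimes u^\psi)(D_0)$ is invertible over $\mathbb C((u))$. The pole order of its inverse is bounded independently of $U$ and $l$. Fix $l$ large. Then $\det(U\otimes u^\psi)(D)\neq0$ for every $U$.

Consequently
$$\mu(U):=m\big(\det(U\otimes u^\psi)(D)\big)$$
is finite, additive and continuous in $U$. For $U=\ell^2(G/K)$, this determinant is the Alexander polynomial of $(K,\psi)$, up to cyclotomic factors and a substitution $u\mapsto u^d$. These changes preserve Mahler measure.

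**The tower.** Let $K_1\lhd G$ have finite index, and let $\epsilon>0$. Choose a finite index subgroup $F_1\lhd F$, with no short nontrivial elements, such that $F_1,\bar F_1\le K_1$. Put $K=K_1\cap r^{-1}(F_1)$. Then $K\lhd G$, and $K\cap F=F_1$ and $K\cap\bar F=\bar F_1$.

Let $\mathbb X$ be the torus of characters of $K$ of the form $(\chi r)s^\phi$, with $\chi\in\mathrm{Hom}(F_1,\mathbb T)$ and $s\in\mathbb T$. It is invariant under conjugation by $G$, and contains $u^\psi|_K$ for all $u\in\mathbb T$. Translation invariance, followed by Jensen's formula in $s$, gives
$$\int_{\mathbb X}\mu(\mathrm{Ind}_K^G\xi)\,d\xi=\int_{\mathbb X}\log|\det(\mathrm{Ind}_K^G\xi)(D)|\,d\xi\ \ge\ \int\log|\det(\mathrm{Ind}_K^G\chi r)(D_0)|\,d\chi.$$
By Mackey's formula, the restrictions of $\mathrm{Ind}_K^G\chi r$ to $F$ and to $\bar F$ are sums of copies of $\mathrm{Ind}_{F_1}^F\chi$. Apply Lemma 7.1 to both nontrivial diagonal entries of $D_0$. The last integral is at least $[G:K](\log\frac43-\epsilon)$.

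By continuity, the first integral is approximated by the average over the $k$-torsion points of $\mathbb X$, for large $k$. Their common kernel $K_2$ is normal in $G$, and the sum of the corresponding induced representations is $\ell^2(G/K_2)$. Thus
$$\mu(\ell^2(G/K_2))\ge[G:K_2](\log\tfrac43-2\epsilon).$$
By (1.3), for some $q$ the subgroup $K_3=K_2\cap\psi^{-1}(q\,\psi(K_2))$ satisfies
$$\log t(K_3)\ge[G:K_3](\log\tfrac43-3\epsilon).$$
It is normal in $G$ and contained in $K_1$. Since $K_1$ and $\epsilon$ were arbitrary and $G$ is residually finite, iteration proves Theorem C. ∎
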